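\documentclass[fleqn,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{On planar minimizers with a convex gradient constraint: characteristics,
liquid regions and frozen segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a compact convex set $N\subset\R^2$ with nonempty interior and a convex
function $F$ on $N$, we study minimizers of
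\[ I(u)=\int_\Omega F(\nabla u)\,dx,\qquad \nabla u\in N, \]
for $\Omega\subset\R^2$, with no smoothness or ellipticity assumption on $F$ or $N$.
First, if $F$ is strictly convex in the interior of $N$, we prove that $\nabla u$ can
be discontinuous only on segments which reach $\partial\Omega$, are perpendicular to a
flat side of $N$, and saturate the constraint. In particular minimizers are $C^1$
whenever $N$ is strictly convex. Second, for arbitrary convex $F$, we prove that
$H(\nabla u)$ is continuous for every continuous $H$ that vanishes on $\partial N$ and
wherever $F$ fails to be locally strictly convex. De Silva and Savin obtained these
properties for polygons $N$ and strictly convex $F$ that are smooth outside a finite
set. The proof resembles the entropy analysis of zero-energy states of generalized
Eikonal equations, with the total curvature of the graph in the role of the energy.
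\end{abstract}

\section{Introduction}

The constrained functional
\begin{align*}
I(u)=\int_\Omega F(\nabla u)\,dx,\qquad \Omega\subset\R^2,\quad u\colon\Omega\to\R,
\quad\nabla u\in N,
\end{align*}
with $N$ and $F$ convex, governs limit shapes of random tilings and random surfaces
\cite{CKP,KOS,Sh}, as well as maximal surfaces in Minkowski space \cite{BS}. A
minimizer typically has a \emph{liquid} region, where $\nabla u$ is interior to $N$,
and a \emph{frozen} region, where it solves the Eikonal-type equation
$\nabla u\in\partial N$.

The basic regularity theorem is due to De Silva and Savin \cite{DS}. If $N$ is a
polygon, and $F$ is strictly convex in its interior and smooth there except at finitely
many points, then $u$ is $C^1$ away from certain frozen segments. These hypotheses fit
dimer models, whose surface tension $F$ is explicit; see \cite{ADPZ} for much finer
results in that case. For general random surfaces $F$ is defined by a thermodynamic
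limit, and the general theorems \cite{Sh,LaT} give strict convexity but no smoothness.
To our knowledge it has remained open whether strict convexity is enough. We show that
it is, for every convex constraint. We treat two questions:
\begin{itemize}
\item the location of the discontinuities of $\nabla u$;
\item the continuity of $\nabla u$ in the liquid region, and its behavior at the
boundary of that region, when $F$ is merely convex.
\end{itemize}

Recent progress on non-smooth integrands concerns the equation
$\nabla\cdot G(\nabla u)=0$ with $G$ continuous and strictly monotone on all of $\R^2$.
Lacombe and Lamy \cite{LL} prove $C^1$ regularity of Lipschitz solutions when
ellipticity fails from both sides at only finitely many slopes. Building on \cite{La},
Lamy and Tione \cite{LT} treat degeneracy along curves, and show in general that the
set of non-differentiability is $\mathcal H^1$-negligible. In that setting the flux
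$G(\nabla u)$ is bounded. Where a constraint is active the flux may be unbounded or
undefined, and discontinuities along lines do occur (Remark~\ref{r:sharp}).

Our argument resembles the analysis by Lamy, Lorent and Peng \cite[\S\S3--4]{LLP} of
the generalized Eikonal equation, which extends \cite{DKMO,JOP}. They use discontinuous
entropies that cut the curve of states at a single point. When the productions of these
entropies vanish, the solution is constant along straight characteristics and its only
singularities are vortices. No quantitative convexity is needed.
In our problem the states are not confined to a given curve, and we
cut along level lines of the gradient. The errors made by cutting are
controlled by $\int|\det\nabla^2u|$, and this yields straight characteristics at small
scales (Section~\ref{s:char}). Vortices with liquid slopes are then excluded by a
computation along the curve of states, similar to that of the jump costs in
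\cite[\S6]{LLP}.

Several ideas are borrowed. That the Monge--Amp\`ere measure of a blow-up
concentrates at the origin, and that this helps to prove homogeneity, is due to
\cite{LT}. Straightness of the level sets of a degenerate gradient is classical for
$C^2$ and $C^1$ functions \cite{HN,Ko}; we need a version for limits that may have
folds. Splitting a graph by its tangent planes is a method of \cite{Sa,DS}, and the
degree argument in Lemma~\ref{l:approx} is in the spirit of Lewy \cite{Le}. No theorem
from these papers is used in the proofs.

Precise statements follow. Section~\ref{s:approx} constructs smooth approximations, and
Section~\ref{s:thin} contains the comparison arguments that replace a bound on the
flux. Section~\ref{s:char} constructs characteristics. Section~\ref{s:zero} proves the
rigidity of zero-curvature states and Theorem~\ref{t:liquid}.
Section~\ref{s:frozen} proves Theorem~\ref{t:main}.

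\subsection{Notations and assumptions}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and $N\subset\R^2$ a compact
convex set with nonempty interior. The function $F\colon\R^2\to\R\cup\{+\infty\}$ is
convex, lower semicontinuous, finite in $\inte N$ and infinite outside $N$. Adding a
constant, we assume $F\geq0$. A \emph{minimizer} is a function
$u\in W^{1,\infty}(\Omega)$ with $I(u)<\infty$ and $I(u)\leq I(w)$ for all
$w\in u+H^1_0(\Omega)$.

We write $h(\nu)=\max_{p\in N}p\cdot\nu$, and $i$ for the rotation by $\pi/2$. A
\emph{side} of $N$ is a maximal nontrivial segment in $\partial N$. There are at most
countably many sides. The set of liquid slopes is the open set
\begin{align*}
\U=\{p\in\inte N\colon F\text{ is strictly convex in a neighborhood of }p\}.
\end{align*}
Since $F$ is not affine on any segment issued from a point of $\U$, we have
\begin{align}\label{eq:strict}
F(q)>F(p)+\sigma\cdot(q-p)\qquad\text{for }p\in\U,\ \sigma\in\partial F(p),\ q\neq p.
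\end{align}
Let $\RR(x_0)$ be the intersection over $r>0$ of the essential ranges of $\nabla u$ on
$B_r(x_0)$. We say that $\nabla u$ is continuous at $x_0$ if $\RR(x_0)$ is a single
point. If this holds throughout an open set, then $u$ is $C^1$ there. Subsequences are
not relabeled, and compact sets converge in the Hausdorff sense.

\subsection{Frozen segments}

Our main result extends \cite[Theorem~1.3]{DS} to all convex constraints and all
strictly convex integrands.

\begin{thm}\label{t:main}
Assume that $F$ is strictly convex in $\inte N$, and let $u$ be a minimizer. If
$\nabla u$ is not continuous at $x_0\in\Omega$, then there are a side of $N$, with
outer unit normal $\nu$, and a segment parallel to $\nu$ that joins $x_0$ to
$\partial\Omega$ inside $\Omega$, on which
\begin{align*}
u(x_0+t\nu)=u(x_0)+t\,h(\nu).
\end{align*}
\end{thm}

Nothing more is assumed about $F$ on $\partial N$. It may be affine on the sides, as in
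dimer models, or infinite. Let $u_-$ and $u_+$ be the smallest and largest functions
with gradient in $N$ and the same boundary values as $u$.

\begin{cor}\label{c:C1}
Under the assumptions of Theorem~\ref{t:main}, $u$ is $C^1$ in $\{u_-<u<u_+\}$. If $N$
is strictly convex, then $u\in C^1(\Omega)$.
\end{cor}

\begin{rem}\label{r:sharp}
The condition on $N$ is sharp. Suppose that $N$ has a side $[p_1,p_2]$ with normal
$\nu$, that $F(p_1),F(p_2)<\infty$, and that $0\in\Omega$. Let
$u(x)=\max(p_1\cdot x,p_2\cdot x)$. Any competitor $w$ with finite energy satisfies
$\partial_\nu w\leq h(\nu)=\partial_\nu u$, and hence $w=u$. So $u$ is a minimizer
which is not $C^1$.
\end{rem}

\subsection{Liquid regions}

The second result needs only convexity of $F$, and is used in the proof of
Theorem~\ref{t:main}.

\begin{thm}\label{t:liquid}
Let $u$ be a minimizer and $x_0\in\Omega$. If $\RR(x_0)$ meets $\U$, then $\nabla u$ is
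continuous at $x_0$. Consequently $H(\nabla u)$ has a continuous representative in
$\Omega$ for every $H\in C^0(N)$ that vanishes on $N\setminus\U$.
\end{thm}

Thus the liquid region $\{x\colon\RR(x)\subset\U\}$ is open, $u$ is $C^1$ in it, and
$\nabla u$ approaches $\partial\U$ at its boundary in $\Omega$. Theorems~\ref{t:main}
and \ref{t:liquid} apply to any planar limit shape whose surface tension is strictly
convex in the interior of a compact set of admissible slopes.

\begin{rem}
Taking for $N$ a large disk, Theorem~\ref{t:liquid} also covers Lipschitz minimizers
of finite convex integrands, including the strictly convex ones considered in the first
part of \cite{DS}. The statements of this type in \cite{SV,CF} assume ellipticity
outside a convex degeneracy set, while here $N\setminus\U$ has no prescribed shape and
no ellipticity is assumed in $\U$. On the other hand, we do not allow a source term,
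and we assert no modulus of continuity. In dimension four the statement fails already
without constraint \cite{Mo}.
\end{rem}

\section{Approximation}\label{s:approx}

In this section we approximate a minimizer $u$ by smooth functions with locally bounded
total curvature. Let $d(p)=\dist(p,N)$, let $\pi_N$ be the projection onto $N$, and let
$\rho_k$ be an even mollifier supported in $B_{k^{-3}}$. Set
\begin{align*}
F^k(p)=\min_q\,\bigl(F(q)+k|p-q|\bigr),\qquad
F_k=\Bigl(F^k+\frac{k^4}2d^2\Bigr)*\rho_k+\frac{|p|^2}{2k}.
\end{align*}
The functions $F^k$ are convex and $k$-Lipschitz. They increase to $F$, and agree with
$F$ on any compact subset of $\inte N$ for large $k$. Each $F_k$ is smooth, with
Hessian between two positive constants, and
\begin{align}\label{eq:Fk}
\begin{aligned}
&F_k\geq F^k+\tfrac12k^4d^2\ \text{ in }\R^2,\qquad F_k\leq F+C/k\ \text{ in }N,\\
&\bigl|k^{-4}\nabla F_k(p)-(p-\pi_N(p))\bigr|\leq Ck^{-3}(1+|p|).
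\end{aligned}
\end{align}
In particular $F_k\to F$ locally uniformly in $\inte N$. By weak lower semicontinuity of
$\int F^j$ and monotone convergence in $j$, for any bounded open set $V$,
\begin{align}\label{eq:lsc}
\int_VF(\nabla w)\leq\liminf_{k\to\infty}\int_VF_k(\nabla w_k)
\qquad\text{if }w_k\rightharpoonup w\text{ in }H^1(V).
\end{align}

Weak solutions of
\begin{align}\label{eq:EL}
\nabla\cdot\nabla F_k(\nabla w)=0
\end{align}
are smooth and satisfy $\tr(\nabla^2F_k(\nabla w)\nabla^2w)=0$. We use three classical
properties.
\begin{itemize}
\item[(P1)] The functions $w-\ell$, with $\ell$ affine, and the directional derivatives
of $w$ obey the maximum and minimum principles. Hence
$\nabla w(\overline D)\subset\conv\nabla w(\partial D)$ for $D$ compactly contained in
the domain.
\item[(P2)] We have $\det\nabla^2w<0$ wherever $\nabla^2w\neq0$. We call such points
\emph{nondegenerate}. If $\nabla w$ is not constant on a connected open set $V$, its
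values at nondegenerate points of $V$ are dense in $\nabla w(V)$. Otherwise a level set
of $\nabla w$ would be open and closed in $V$.
\item[(P3)] Let $x$ be a nondegenerate point interior to a closed rectangle $Q$, and
$\ell$ the tangent plane of $w$ at $x$. Then $\{w<\ell\}\cap Q$ has two different
components with $x$ in their closure, and both meet $\partial Q$. Indeed, if the two
negative sectors at the saddle point $x$ were joined, a Jordan curve in
$\{w\leq\ell\}$ would enclose a positive sector, against (P1). The last assertion is
the minimum principle.
\end{itemize}
Let $u_k$ minimize $\int_\Omega F_k(\nabla w)$ in $u+H^1_0(\Omega)$.

\begin{lem}\label{l:approx}
Along a subsequence:
\begin{itemize}
\item[(a)] $u_k$ converges, weakly in $H^1$ and locally uniformly, to a minimizer
$\bar u\in u+H^1_0(\Omega)$;
\item[(b)] $\nabla u_k\to\nabla\bar u$ a.e.\ on $\{\nabla\bar u\in\U\}$;
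\item[(c)] $d(\nabla u_k)\to0$ locally uniformly in $\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:Fk} we have $\int F_k(\nabla u_k)\leq I(u)+C/k$ and
$\int d(\nabla u_k)^2\leq Ck^{-4}$. So $u_k$ has a weak limit $\bar u$, which is a
minimizer by \eqref{eq:lsc}, and $\int F_k(\nabla u_k)\to I(\bar u)$. A function $f$
obeying the maximum and minimum principles satisfies Lebesgue's inequality
\begin{align}\label{eq:leb}
(\osc_{B_r}f)^2\log(R/r)\leq C\int_{B_R}|\nabla f|^2 .
\end{align}
This gives local uniform convergence, and proves (a).

Let $\Delta_k(p,q)=F_k(p)+F_k(q)-2F_k(\frac{p+q}2)\geq0$. Comparing $u_k$ with
$(u_k+\bar u)/2$ gives
\begin{align*}
\int_\Omega\Delta_k(\nabla\bar u,\nabla u_k)
\leq\int_\Omega F_k(\nabla\bar u)-\int_\Omega F_k(\nabla u_k)\longrightarrow0 .
\end{align*}
So the integrand tends to zero a.e.\ along a subsequence. The function
$t\mapsto\Delta_k(p,p+te)$ is nondecreasing for $t\geq0$. For $p\in\U$ and small $t>0$
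its infimum over $|e|=1$ has a positive limit. This proves (b).

Suppose that (c) fails. Then there are $\delta>0$ and a disk $B$ of radius $r$, with
$3B\subset\subset\Omega$, such that $\sup_Bd(\nabla u_k)>\delta$ along a subsequence.
Since $d(\nabla u_k)\to0$ in $L^2$, (P2) gives nondegenerate points $x_k\in B$ where
$p_k=\nabla u_k(x_k)$ satisfies $d_k=d(p_k)>\delta$. We may assume that
$n_k=(p_k-\pi_N(p_k))/d_k$ converges to $n$. Define $v_k$ in $3B$ by
$\nabla v_k=ik^{-4}\nabla F_k(\nabla u_k)$. With $A=\nabla^2F_k(\nabla u_k)$, the
identity $AiA=(\det A)i$ gives $\tr(A\nabla^2v_k)=0$. Moreover $\nabla v_k\to0$ in
$L^2$ by \eqref{eq:Fk}. So $\osc_{2B}v_k\to0$ by \eqref{eq:leb}.

Let $w_k=(u_k,v_k)$ and
\begin{align*}
f_k(\xi)=d_k^{-1}\bigl(w_k(x_k+\xi)-w_k(x_k)-Dw_k(x_k)\xi\bigr),\qquad|\xi|\leq r.
\end{align*}
A subsequence of $f_k$ converges uniformly. The second component of the limit is
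$-in\cdot\xi$. Since $\nabla\bar u\in N$ and $p_k\cdot n_k=h(n_k)+d_k$, the first
component is at most $-r$ at $\xi=rn$ and at least $r$ at $\xi=-rn$. Hence $f_k$ has
winding number $\pm1$ on $\partial B_r$ for large $k$.

On the other hand, $\det Df_k$ is a positive multiple of
$(\nabla u_k-p_k)\cdot(\nabla F_k(\nabla u_k)-\nabla F_k(p_k))$, so it is nonnegative.
Near the origin $f_k=P+O(|\xi|^3)$ with $P$ a homogeneous quadratic map. Its Jacobian
is a positive multiple of $M\xi\cdot\nabla^2F_k(p_k)M\xi$, where $M=\nabla^2u_k(x_k)$
is invertible. Thus $P(\xi)=\frac12DP(\xi)\xi$ does not vanish for $\xi\neq0$, and its
winding number is positive. It is also even, because $P$ is even. So $f_k$ has winding
number at least $2$ on small circles, and hence on $\partial B_r$. This is a
contradiction.
\end{proof}

An \emph{approximating sequence} in an open set $V$ is a sequence of solutions of
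\eqref{eq:EL}, with indices $k\to\infty$, whose domains eventually contain each compact
subset of $V$, and whose gradients satisfy (c) in $V$. It has \emph{vanishing
curvature} in $V'\subset V$ if its Hessian determinants tend to zero in
$L^1_{loc}(V')$.

\begin{lem}\label{l:blowup}
Along a subsequence of $(u_k)$ the following holds. Given $x_0\in\Omega$ and
$r_j\to0$, there are $K_j$ such that, for any choice of $k_j\geq K_j$,
\begin{align*}
\hat u_j(x)=r_j^{-1}\bigl(u_{k_j}(x_0+r_jx)-u_{k_j}(x_0)\bigr)
\end{align*}
is an approximating sequence in $\R^2$ with vanishing curvature in
$\R^2\setminus\{0\}$.
\end{lem}

\begin{proof}
By (P2), (c) and the identity
\begin{align*}
\det\nabla^2w=\partial_{12}(\partial_1w\,\partial_2w)
-\tfrac12\partial_{22}(\partial_1w)^2-\tfrac12\partial_{11}(\partial_2w)^2,
\end{align*}
the measures $\kappa_k=|\det\nabla^2u_k|\,dx$ are locally bounded. We may assume
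$\kappa_k\rightharpoonup\kappa$. Choose $R_j\to\infty$ with $R_jr_j\to0$, and let
$A_j=\{r_j/R_j\leq|x-x_0|\leq R_jr_j\}$. Then $\kappa(A_j)\to0$, and
$\kappa_k(A_j)\leq\kappa(A_j)+1/j$ for $k\geq K_j$, with $K_j\geq j$. Both
\eqref{eq:EL} and the total curvature are invariant under the rescaling.
\end{proof}

The next lemma relates $\bar u$ to $u$.

\begin{lem}\label{l:unique}
We have $\nabla u=\nabla\bar u$ a.e.\ on the set where one of them belongs to $\U$. If
$F$ is strictly convex in $\inte N$, then $u=\bar u$.
\end{lem}

\begin{proof}
Comparison with $(u+\bar u)/2$ shows that $F$ is affine on $[\nabla u,\nabla\bar u]$
a.e., which gives the first assertion.

For the second, suppose that $w=u-\bar u$ has a maximum $M>0$. Let $x_0$ be an extreme
point of $\conv\{w=M\}$, so that $w(x_0)=M$. For small $\xi$, let $u^\xi$ equal
$\max(\bar u,u(\cdot+\xi)-M/2)$ on $\{w>M/4\}$ and $\bar u$ elsewhere. The set
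$D=\{u^\xi>\bar u\}$ is compactly contained in $\{w>M/4\}$. Minimality of $u$ gives
$\int_DF(\nabla u(\cdot+\xi))\leq\int_DF(\nabla\bar u)$, so $u^\xi$ is a minimizer.

Choose $\rho$ so small that $u^\xi=u(\cdot+\xi)-M/2$ on $B_\rho(x_0)$ for all
$|\xi|<2\rho$. Averages of minimizers are competitors. Hence, for a.e.\
$x\in B_\rho(x_0)$, Jensen's inequality for $F$ is an equality for the probability
measure
\begin{align*}
\frac12\,\delta_{\nabla\bar u(x)}
+\frac1{2|B_{2\rho}|}\int_{B_{2\rho}}\delta_{\nabla u(x+\xi)}\,d\xi .
\end{align*}
By \eqref{eq:strict} this measure is a Dirac mass or is supported on a side. If
$\nabla u$ is not constant on $B_\rho(x_0)$, this side is independent of $x$, and
contains $\nabla u$ and $\nabla\bar u$ a.e.\ in $B_\rho(x_0)$. Then $w$ is constant in
the direction normal to it, which contradicts the choice of $x_0$. So $u$ is affine
near $x_0$. The same argument with $\min(u,\bar u(\cdot+\xi)+M/2)$ shows that $\bar u$
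is affine near $x_0$. Then $w$ is constant near $x_0$, again a contradiction. So
$u\leq\bar u$, and symmetrically $\bar u\leq u$.
\end{proof}

\section{Ridges and thin components}\label{s:thin}

In this section we prove two comparison lemmas. Their barriers have liquid slopes, so
no bound on the flux is required. Given a unit vector $n$, we use the coordinates
$z=x\cdot n$ and $s=x\cdot in$. A Lipschitz function $w$ is a \emph{subsolution} of
\eqref{eq:EL} if $\int\nabla F_k(\nabla w)\cdot\nabla\zeta\leq0$ for all compactly
supported Lipschitz $\zeta\geq0$. This is a local property, and the maximum of two
solutions is a subsolution.

\begin{lem}\label{l:ridge}
Let $m\in\U$, and let $f$ be Lipschitz on $[z_1,z_2]$ with
$\max f>\max(f(z_1),f(z_2))$. If $R$ is large enough, no sequence of equi-Lipschitz
subsolutions $w_k$ of \eqref{eq:EL} converges uniformly to $m\cdot x+f(z)$ on
$Q=\{0<s<R,\ z_1<z<z_2\}$. The symmetric statement holds for supersolutions and minima.
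\end{lem}

\begin{proof}
Subtract from $F$ and $F_k$ an affine function supporting $F$ at $m$. This preserves
subsolutions and \eqref{eq:lsc}. Now $F(m)=0$, $F>0$ elsewhere by \eqref{eq:strict},
and $F_k\geq F^k\geq0$ for large $k$. Let $M=\max f$ and
$\delta=M-\max(f(z_1),f(z_2))$, and set
\begin{align*}
\psi=m\cdot x+M-\delta/2+\delta\,|2s/R-1| .
\end{align*}
For large $k$ the function $(w_k-\psi)^+$ has compact support in $Q$. Testing with it
and using convexity, we get
\begin{align*}
\int_{\{w_k>\psi\}}F_k(\nabla w_k)\leq\int_{\{w_k>\psi\}}F_k(\nabla\psi).
\end{align*}
Since $|\nabla\psi-m|=2\delta/R$ and $F$ is Lipschitz near $m$, the upper limit of the
right-hand side is bounded independently of large $R$. The set $\{w_k>\psi\}$
eventually contains $\{|2s/R-1|<1/8,\ f(z)>M-\delta/4\}$. By \eqref{eq:lsc}, the lower
limit of the left-hand side is at least
\begin{align*}
\frac R8\int_{\{f>M-\delta/4\}}F(m+f'(z)n)\,dz .
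\end{align*}
This integral is positive because $f$ is not locally constant on that set. We reach a
contradiction for large $R$.
\end{proof}

The next lemma shows that a sublevel set cannot have a long thin component. The slope
$p_0$ is allowed to lie on $\partial N$.

\begin{lem}\label{l:thin}
Let $\varphi$ be Lipschitz on $\R$ with $\varphi(0)=0$ and $\varphi'\geq a>0$. Assume
that $p_0+bn\in\U$ for some $b\in(0,a)$. Let $w_k$ be an approximating sequence in
$\R^2$ converging locally uniformly to $p_0\cdot x+\varphi(z)$, and let
$\ell_k\to p_0\cdot x$ be affine. Then there is a rectangle
$Q=\{|s|\leq R,\ |z|\leq1\}$ such that, for large $k$, every component of
$\{w_k<\ell_k\}\cap Q$ that meets both $B_{1/2}$ and $\partial Q$ contains the side
$\{z=-1\}$.
\end{lem}

\begin{proof}
The function $f(z)=\min(\varphi(z),0)-bz$ has a strict maximum at $0$. Choose $R$ so
that $R-1$ is large enough for Lemma~\ref{l:ridge}, with this $f$ on $[-1,1]$ and
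$m=p_0+bn$.

Suppose that the conclusion fails along a subsequence. For large $k$ we have
$w_k<\ell_k$ on the side $\{z=-1\}$ and $w_k>\ell_k$ on the side $\{z=1\}$. So the
offending component reaches a lateral side, say $\{s=R\}$. It contains a simple arc
$\Gamma$ that crosses $Q'=Q\cap\{s\geq1\}$ from $\{s=1\}$ to $\{s=R\}$. This arc is
disjoint from the component $T$ of $\{w_k<\ell_k\}\cap Q'$ containing the side
$\{z=-1\}$. Lowering $\ell_k$ by a sufficiently small constant preserves these
properties, so we may assume that $0$ is a regular value of $w_k-\ell_k$.

Let $Q^-$ be the part of $Q'\setminus\Gamma$ containing $T$, and define
\begin{align*}
\tilde w_k=
\begin{cases}
w_k&\text{in }T,\\
\max(w_k,\ell_k)&\text{in }Q^-\setminus T,\\
\ell_k&\text{in }Q'\setminus Q^-.
\end{cases}
\end{align*}
Near $\Gamma$ this function equals $\ell_k$. Near a point of $\partial T$ interior to
$Q'$ it equals $w_k$, because the zero set of $w_k-\ell_k$ is a smooth curve with $T$ on
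one side and $\{w_k>\ell_k\}$ on the other. Thus $\tilde w_k$ coincides locally with
$w_k$, $\ell_k$ or their maximum, and is a subsolution.

For $\e>0$ and large $k$, the set $Q'\cap\{z\leq-\e\}$ lies in $T$, and
$Q'\cap\{z\geq\e\}$ lies outside $Q^-$. In between, $|\tilde w_k-\ell_k|\leq C\e$.
Hence $\tilde w_k\to m\cdot x+f(z)$ uniformly in $Q'$, which contradicts
Lemma~\ref{l:ridge}.
\end{proof}

\section{Characteristics}\label{s:char}

In this section we show that vanishing curvature produces straight characteristics.
The equation enters only through (P1).

Let $B$ be a disk, $f$ smooth near $\overline B$, and $g\colon\R^2\to\R$ smooth. We call
$t$ \emph{regular} if it is a regular value of $g(\nabla f)$ and of its restriction to
$\partial B$. Almost every $t$ is regular. The level set
$\Gamma_t=\{x\in\overline B\colon g(\nabla f)=t\}$ is then a finite disjoint union of
Jordan curves in $B$ and of \emph{crosscuts}, that is, simple arcs meeting $\partial B$
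exactly at their endpoints. Let
\begin{align*}
\Lambda(t)=\int_{\Gamma_t}|\nabla^2f\,\tau|\,d\mathcal H^1,
\end{align*}
where $\tau$ is the unit tangent. This is the total variation of $\nabla f$ along
$\Gamma_t$. The coarea formula and the identity $MiM=(\det M)i$ for symmetric $M$ give
\begin{align}\label{eq:coarea}
\int_\R\Lambda(t)\,dt\leq\int_B|\nabla g(\nabla f)|\,|\det\nabla^2f|\,dx .
\end{align}

Fix a regular $t$ and a component $U$ of $\{x\in\overline B\colon g(\nabla f)<t\}$.
Each component $\gamma$ of $\Gamma_t$ that bounds $U$ splits $\overline B$ in two. Let
$W_\gamma$ be the closed part not containing $U$. These sets are disjoint and their
union is $\overline B\setminus U$. Let $\ell_\gamma$ be the tangent plane of $f$ at a
point of $\gamma$. The \emph{truncation} $\tilde f$ equals $f$ on $U$ and $\ell_\gamma$
on each $W_\gamma$.

The fields $(\nabla f-\nabla\ell_\gamma)\mathbf 1_{W_\gamma}$ removed from $\nabla f$
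are analogous to the discontinuous entropies of \cite{LLP}. The following lemma
says that what remains is almost a gradient.

\begin{lem}\label{l:trunc}
For all $x,y\in\overline B$,
\begin{align*}
\tilde f(y)-\tilde f(x)\leq\max_{q\in\nabla f(\overline U)}q\cdot(y-x)
+2\diam(B)\Lambda(t).
\end{align*}
\end{lem}

\begin{proof}
For fixed $y'\in\gamma$, the derivative along $\gamma$ of
$x'\mapsto f(x')+\nabla f(x')\cdot(y'-x')$ is $(y'-x')\cdot\nabla^2f\,\tau$. Hence
$|f-\ell_\gamma|\leq\diam(B)\Lambda_\gamma$ on $\gamma$, where $\Lambda_\gamma$ is the
contribution of $\gamma$ to $\Lambda(t)$.

Follow the segment from $x$ to $y$. In $U$ we use $f$. On meeting a set $W_\gamma$, we
use $\ell_\gamma$ up to the last point of the segment in $W_\gamma$. All gradients used
lie in $\nabla f(\overline U)$. Each $W_\gamma$ is used at most once, and costs an
error of at most $2\diam(B)\Lambda_\gamma$.
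\end{proof}

For the next two lemmas we consider smooth functions $f_k$ near $\overline B$ with
\begin{align}\label{eq:zero}
\sup_k\|\nabla f_k\|_{L^\infty(B)}<\infty,\qquad f_k\to f\text{ uniformly},\qquad
\int_B|\det\nabla^2f_k|\to0 .
\end{align}
By \eqref{eq:coarea}, for each $t$ there are regular values $t_k\to t$ with
$\Lambda_k(t_k)\to0$. A \emph{leaf of slope $p$} is a limit, along a subsequence, of
compact connected sets $X_k\subset\overline B$ with $\sup_{X_k}|\nabla f_k-p|\to0$.

\begin{lem}\label{l:convex}
If $X$ is a leaf of slope $p$, then $f-p\cdot x$ is constant on $\conv X$.
\end{lem}

\begin{proof}
We may assume that $p=0$ and that $f$ vanishes at a point of $X$. For each $j$, choose
regular levels $\delta_{j,k}^2$ for $g(q)=|q|^2$, with $\delta_{j,k}\to2^{-j}$ and
$\Lambda_k(\delta_{j,k}^2)\to0$ as $k\to\infty$. Let $U_{j,k}$ be the component of
$\{|\nabla f_k|<\delta_{j,k}\}$ containing $X_k$, and $\tilde f_{j,k}$ the
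corresponding truncation. Along a diagonal subsequence $\overline U_{j,k}\to C_j$ for
every $j$. The sets $C_j$ are compact, connected and decreasing. So $C=\bigcap_jC_j$ is
compact and connected, and it contains $X$. By Lemma~\ref{l:trunc},
$|f|\leq2^{-j}\diam B$ on $C_j$. Hence $f=0$ on $C$, and it suffices to prove that $C$
is convex.

Let $y\in\overline B\setminus C$, and let $W$ be its component in
$\overline B\setminus C$. For large $j$ and then large $k$, the point $y$ lies in one
of the sets $W_\gamma$ associated with $U_{j,k}$. Denote by $\ell_{j,k}$ the
corresponding affine function, so that $|\nabla\ell_{j,k}|=\delta_{j,k}$. Any $y'\in W$
is joined to $y$ by a path in $W$. This path avoids $C_j$ for large $j$, so $y'$ lies in
the same $W_\gamma$ for large $k$. Since $f=0$ on $C$, Lemma~\ref{l:trunc} gives
\begin{align*}
\limsup_{k\to\infty}|\ell_{j,k}(y')|\leq2^{-j}\dist(y',C).
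\end{align*}
Extract a limit of $\ell_{j,k}/\delta_{j,k}$, first in $k$ and then in $j$. We obtain an
affine function $\lambda$ with $|\nabla\lambda|=1$ and $|\lambda|\leq\dist(\cdot,C)$ on
$W$.

Thus $\lambda$ vanishes on the relative boundary of $W$ in $\overline B$. Each of the
convex sets $\overline B\cap\{\pm\lambda>0\}$ is therefore contained in $W$ or disjoint
from it. If both are contained in $W$, then $C\subset\{\lambda=0\}$ is a segment or a
point, and we are done. Otherwise one of them, say $\overline B\cap\{\lambda<0\}$, is
nonempty and disjoint from $W$. Since $W$ is relatively open, it equals
$\overline B\cap\{\lambda>0\}$. Then $C\subset\{\lambda\leq0\}$ and $y\notin\conv C$.
As $y$ was arbitrary, $C$ is convex.
\end{proof}

\begin{lem}\label{l:crosscut}
Assume in addition that the gradients $\nabla f_k$ satisfy the convex hull property in
{\rm(P1)}. Let $x_k,y_k\in B$. For all $t$ outside a countable set depending only on
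$f$ and $g$, the inequalities
\begin{align*}
\limsup g(\nabla f_k(x_k))<t<\liminf g(\nabla f_k(y_k))
\end{align*}
imply the following. Along a subsequence there are crosscuts $\gamma_k$ separating
$x_k$ from $y_k$ and converging to a segment, on which $\nabla f_k$ converges uniformly
to some $p$ with $g(p)=t$.
\end{lem}

\begin{proof}
Choose regular $t_k\to t$ with $\Lambda_k(t_k)\to0$, and let $U$ be the component of
$\{g(\nabla f_k)<t_k\}$ containing $x_k$. The point $y_k$ lies in some $W_{\gamma_k}$.
Along a subsequence $\gamma_k$ converges to a leaf $X$ of slope $p$, with $g(p)=t$. If
$\gamma_k$ were closed, it would enclose $x_k$ or $y_k$. By (P1) the gradient at that
point would tend to $p$, which is excluded. So $\gamma_k$ is a crosscut for large $k$.

There are only countably many $q$ such that $f$ is affine with gradient $q$ on some
nonempty open set. We exclude the corresponding values $g(q)$. Then $\conv X$ has empty
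interior by Lemma~\ref{l:convex}, so $X$ is a segment.
\end{proof}

Finally we show that a single entire characteristic forces one-dimensional symmetry.

\begin{lem}\label{l:1D}
Let $f_k$ satisfy \eqref{eq:zero} on every disk centered at the origin, with
$\limsup_k\|\nabla f_k\|_\infty\leq L$ for a constant $L$ independent of the disk.
Assume that in each such disk the diameter on $\{z=0\}$ is a leaf of slope $0$. Then
$f$ depends only on $z$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:convex} we may assume $f=0$ on the axis $\{z=0\}$, so that
$|f|\leq L|z|$. Fix $r,\delta>0$, set $r_1=r+4Lr/\delta$, and work in $B=B_R$ with
$R>r_1+2r$. Choose regular levels $t_k\to\delta$ of $\partial_sf_k$ with
$\Lambda_k(t_k)\to0$. Let $U_k$ be the component of $\{\partial_sf_k<t_k\}$ containing
the sets that converge to the diameter, and $\tilde f_k$ the truncation. We claim that
$\tilde f_k(y)\to f(y)$ for all $y\in B_r$. Lemma~\ref{l:trunc} then gives
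$\partial_sf\leq\delta$ in $B_r$. Since $r$, $\delta$ and the orientation of $s$ are
arbitrary, this proves the lemma.

It suffices to consider a subsequence along which $y\in W_{\gamma_k}$, the curves
$\gamma_k$ converge to a leaf $X$, and $\ell_{\gamma_k}\to\ell$. Then
$\partial_s\ell=\delta$, $|\nabla\ell|\leq L$, and $f=\ell$ on $\conv X$ by
Lemma~\ref{l:convex}. So the claim holds if $y\in\conv X$.

Suppose that $y\notin\conv X$. Every point of the diameter is a limit of points of
$U_k$, so every path in $B$ from $y$ to the axis meets $X$. In particular $X$ meets the
perpendicular segment from $y$ to the axis. Together with $|\ell|\leq L|z|$ on $X$,
this gives $X\cap\{|z|\leq r\}\subset\{|s|\leq r_1\}$. Now take a line through $y$ that
misses $\conv X$. Follow it in a direction in which $|z|$ does not increase, until
$z=0$ or $|s|=r_1+r$. In the latter case continue perpendicularly to the axis. This
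path avoids $X$, a contradiction.
\end{proof}

\section{Zero-curvature states}\label{s:zero}

In this section we prove Theorem~\ref{t:liquid}. The first step is that, in the absence
of curvature, gradients cannot oscillate near a liquid slope.

\begin{prop}\label{p:equi}
Let $w_k$ be an approximating sequence with vanishing curvature near $x_0$. If
$x_k,y_k\to x_0$ and $\nabla w_k(x_k)\to p\in\U$, then $\nabla w_k(y_k)\to p$.
\end{prop}

\begin{proof}
Otherwise $|\nabla w_k(y_k)-p|\geq\delta$ along a subsequence, with
$B_\delta(p)\subset\U$. After adding constants and extracting, \eqref{eq:zero} holds
for $w_k$ on a disk $B$ centered at $x_0$.

\emph{Step 1: two leaves share a segment.} Apply Lemma~\ref{l:crosscut} with
$g(q)=|q-p|^2$ at four different levels in $(0,\delta^2)$. We obtain disjoint crosscuts
$\gamma_k^1,\dots,\gamma_k^4$, each separating $x_k$ from $y_k$. Their limits are
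segments $X^j\ni x_0$, which are leaves with distinct slopes in $B_\delta(p)$. Such
crosscuts are nested, so we may label them in such a way that $\gamma_k^j$ separates
$\gamma_k^{j-1}$ from $\gamma_k^{j+1}$ for $j=2,3$.

The limits of the two endpoints of $\gamma_k^j$ are equal or antipodal. If they are
equal for $j=2$ or $j=3$, one of the two arcs of $\partial B$ cut off by $\gamma_k^j$
shrinks to a point. This arc contains the endpoints of $\gamma_k^{j-1}$ or of
$\gamma_k^{j+1}$, so two of the segments contain the same radius. Otherwise $X^2$ and
$X^3$ are diameters. The endpoints of $X^3$ lie in one closed half circle bounded by
those of $X^2$, so $X^2=X^3$. In all cases two of the leaves, with slopes $p^1\neq p^2$
in $B_\delta(p)$, contain a common radius.

\emph{Step 2: blow-up on that radius.} Rescale around its midpoint at scales
$r_j\to0$. Choose $k_j$ so large that the two crosscuts are within $r_j/j$ of their
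limits. We obtain an approximating sequence in $\R^2$ with vanishing curvature, which
we call again $w_k$, converging to some $w$ with $w(0)=0$. In each disk centered at the
origin, subarcs of the two crosscuts converge to the diameter on a fixed line
$\{x\cdot n=0\}$. This diameter is thus a leaf for both slopes. By
Lemma~\ref{l:convex} we have $p^2=p^1+cn$, and we orient $n$ so that $c>0$. By
Lemma~\ref{l:1D},
\begin{align*}
w=p^1\cdot x+f(z),\qquad f(0)=0 .
\end{align*}
Apply Lemma~\ref{l:ridge} to $w_k$, as subsolutions and as supersolutions, with
$m=(p^1+p^2)/2$. On every interval, $f(z)-cz/2$ stays between its values at the
endpoints, so it is monotone. Hence either $f'\geq c/2$ a.e.\ or $f'\leq c/2$ a.e. In
the first case set $p_0=p^1$. In the second set $p_0=p^2$ and reverse $n$. In both
cases $w=p_0\cdot x+\varphi(z)$ with $\varphi(0)=0$ and $\varphi'\geq c/2$.

\emph{Step 3: conclusion.} Both $p^1$ and $p^2$ are limits of gradients at points
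tending to $0$. By (P2) there are nondegenerate points $x_k'\to0$ with
$\nabla w_k(x_k')\to p_0$. The tangent planes $\ell_k$ at these points converge to
$p_0\cdot x$. The two different components given by (P3) must both contain the side
$\{z=-1\}$ in Lemma~\ref{l:thin}, which is impossible.
\end{proof}

The second step is a rigidity result for blow-ups.

\begin{prop}\label{p:rigid}
Let $w_k$ be an approximating sequence in $\R^2$ with vanishing curvature in
$\R^2\setminus\{0\}$. Assume that $x_k\to x_*\neq0$ and
$\nabla w_k(x_k)\to p_*\in\U$. Then $\nabla w_k\to p_*$ locally uniformly in $\R^2$,
along a subsequence.
\end{prop}

\begin{proof}
Normalize $w_k(0)=0$. Along a subsequence, $w_k\to w$ locally uniformly, and the graphs
of $\nabla w_k$ converge in the Kuratowski sense to a closed set
$\Sigma\subset\R^2\times N$ with nonempty fibers $\Sigma(x)$. Let
\begin{align*}
O=\{x\neq0\colon\Sigma(x)\cap\U\neq\emptyset\}.
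\end{align*}
By Proposition~\ref{p:equi}, $\Sigma(x)$ is a single point $p(x)$ for $x\in O$. Since
$\Sigma$ is closed, $O$ is open, $p$ is continuous, and $\nabla w_k\to p=\nabla w$
locally uniformly in $O$. For the same reason,
\begin{align}\label{eq:closed}
x_j\in O,\quad x_j\to x\neq0,\quad p(x_j)\to q\in\U
\quad\Longrightarrow\quad x\in O,\quad p(x)=q .
\end{align}
The fluxes $\nabla F_k(\nabla w_k)$ are locally bounded in $O$. A weak* limit $\sigma$
satisfies
\begin{align}\label{eq:flux}
\nabla\cdot\sigma=0,\qquad\sigma\in\partial F(p)\quad\text{a.e.\ in }O .
\end{align}
Let $S$ be the set of points of $O$ near which $p$ is not constant. If $S$ is empty,
then $\{p=p_*\}$ is open and closed in $\R^2\setminus\{0\}$ by \eqref{eq:closed}, and
the conclusion follows from (P1). We assume $S\neq\emptyset$ and derive a
contradiction.

\emph{Step 1: characteristics.} We claim that through each $x\in S$ there is a line
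with the following properties. If $L_x$ denotes the component containing $x$ of this
line minus the origin, then $L_x\subset O$ and $p$ is constant on $L_x$. Moreover, no
segment in $O$ on which $p$ is constant crosses $L_x$ transversally.

Let $B\ni x$ be a disk with $0\notin\overline B$. Take $y\in B$ close to $x$ with
$[x,y]\subset O$ and $p(y)\neq p(x)$. Apply Lemma~\ref{l:crosscut} with
$g(q)=(p(y)-p(x))\cdot q$. We get a segment $X$, which is a leaf of some slope
$p'\notin\{p(x),p(y)\}$ and meets every path from $x$ to $y$ in $\overline B$. As $X$
meets $[x,y]$, the slope $p'$ is a value of $p$ on $[x,y]$. So $X\subset O$ and $p=p'$
on $X$. In particular $x,y\notin X$, and $X$ must be a full chord of $B$.

Letting $y\to x$ and using \eqref{eq:closed}, we find a chord through $x$ on which
$p=p(x)$. It is a limit of chords on which $p$ takes other constant values. A segment
on which $p$ is constant cannot cross it transversally in $B$, because it would also
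meet these nearby chords. In particular the chords obtained from different disks $B$
lie on the same line. Every compact segment of $L_x$ containing $x$ lies in such a
disk, so the claim follows.

\emph{Step 2: characteristics are rays from the origin.} Suppose instead that
$L_x=\{x_2=c\}$ with $c>0$, after a rotation. If $y\in S$ and $y_2>0$, then $L_y$ is
horizontal, since otherwise it would cross $L_x$. Consider the horizontal line through
a point of $O$ near $x$. Either it meets $S$, and is a characteristic, or $p$ is
locally constant along it. By \eqref{eq:closed}, in both cases it lies in $O$ and $p$
is constant on it.

So $p=p(x_2)$ in a strip around $L_x$, and $p_1$ is constant there because $p$ is a
gradient. Average $\sigma$ over long horizontal translations and take a weak* limit.
The limit $\bar\sigma(x_2)$ still satisfies \eqref{eq:flux}, so $\bar\sigma_2$ is
constant. Thus $(\bar\sigma(t)-\bar\sigma(t'))\cdot(p(t)-p(t'))=0$ for a.e.\ $t,t'$. By
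\eqref{eq:strict}, $p$ is constant in the strip, which contradicts $x\in S$.

Arguing with rays as we just did with horizontal lines, we see that $O$ is a cone and
that $p$ is $0$-homogeneous in $O$.

\emph{Step 3: there are no liquid vortices.} Rotate a point of $S$ to the positive
$x_2$-axis, and set $t=x_1/x_2$. In a sector around this axis,
\begin{align*}
w=x_2\varphi(t),\qquad p(t)=(\varphi',\varphi-t\varphi'),
\end{align*}
where $\varphi\in C^1$ and $\varphi'$ is not constant. Averaging $\sigma$ over
dilations, with respect to $d\lambda/\lambda$, we may assume that it is
$0$-homogeneous. Then $\sigma(t)=(\psi-t\psi',-\psi')$ for a Lipschitz function $\psi$.
For a.e.\ $t$ and all $t'$,
\begin{align}\label{eq:pair}
\sigma(t)\cdot(p(t')-p(t))=\psi(t)\bigl(\varphi'(t')-\varphi'(t)\bigr)
+\psi'(t)\int_t^{t'}\bigl(\varphi'(t')-\varphi'(\tau)\bigr)\,d\tau .
\end{align}
The subgradient inequalities at $t$ and at $t'$ therefore give
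\begin{align*}
F(p(t'))-F(p(t))=\psi(t)\bigl(\varphi'(t')-\varphi'(t)\bigr)+o(|t'-t|),
\end{align*}
uniformly on compact intervals. By continuity this holds for all $t,t'$. Summing over
partitions, we obtain $d(F\circ p)=\psi\,d\varphi'$ in the Riemann--Stieltjes sense.

Replacing $(w,\sigma,F)$ by $(-w,-\sigma,F(-\,\cdot))$ if necessary, we may assume that
$\varphi'$ increases between some pair of points. Taking a last minimum point, we find
$t_0<t_1$ such that $a(t)=\varphi'(t)-\varphi'(t_0)$ is positive on $(t_0,t_1]$. Let
$A(t)=\int_{t_0}^ta$. Integration by parts and \eqref{eq:pair} give
\begin{align}\label{eq:energy}
F(p(t))-F(p(t_0))&=\psi(t)a(t)-\int_{t_0}^ta\psi'\,d\tau,\\
\sigma(t)\cdot(p(t)-p(t_0))&=\psi(t)a(t)-\psi'(t)A(t).\nonumber
\end{align}
By convexity the first quantity is at most the second. Hence, for a.e.\
$t\in(t_0,t_1)$,
\begin{align*}
\psi'(t)\leq\mu(t):=\frac1{A(t)}\int_{t_0}^ta\psi'\,d\tau,\qquad
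\mu'=\frac aA\,(\psi'-\mu)\leq0 .
\end{align*}
So $c=\mu(t_0+)$ exists, it is finite, and $\psi'\leq c$ a.e. Since $\mu(t)$ is an
average of $\psi'$ over $(t_0,t)$, there are points $t_j\downarrow t_0$ at which
\eqref{eq:flux} holds and $\psi'(t_j)\to c$. It follows that
$\sigma_*=(\psi(t_0)-t_0c,-c)$ belongs to $\partial F(p(t_0))$. From \eqref{eq:energy}
we compute
\begin{align*}
F(p(t))-F(p(t_0))-\sigma_*\cdot(p(t)-p(t_0))
=\int_{t_0}^t\bigl(\psi'(\tau)-c\bigr)\bigl(a(t)-a(\tau)\bigr)\,d\tau .
\end{align*}
Let $t$ maximize $a$ on $[t_0,t_1]$. The right-hand side is then nonpositive. The
left-hand side is positive by \eqref{eq:strict}, since $a(t)>0$. This contradiction
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:liquid}]
By Lemma~\ref{l:unique} it suffices to consider $\bar u$. Let $p\in\RR(x_0)\cap\U$. By
Lemma~\ref{l:approx}(b) there are points $y_j\to x_0$, $y_j\neq x_0$, such that
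$\nabla\bar u(y_j)\to p$ and $\nabla u_k(y_j)\to\nabla\bar u(y_j)$ as $k\to\infty$. Set
$r_j=|y_j-x_0|$ and fix $\e>0$.

We claim that for some $j$ the inclusion $\nabla u_k(B_{r_j}(x_0))\subset B_\e(p)$
holds for infinitely many $k$. Otherwise we can choose $k_j\geq K_j$ in
Lemma~\ref{l:blowup} such that the inclusion fails for every $j$, while
$\nabla u_{k_j}(y_j)\to p$. The rescaled points $y_j$ lie on the unit circle, so this
contradicts Proposition~\ref{p:rigid}.

By weak convergence, $|\nabla\bar u-p|\leq\e$ a.e.\ in $B_{r_j}(x_0)$. Hence
$\RR(x_0)=\{p\}$. If $H$ vanishes on $N\setminus\U$, it is therefore constant on
$\RR(x)$ for every $x\in\Omega$. This constant defines a continuous representative of
$H(\nabla u)$.
\end{proof}

\section{Frozen segments}\label{s:frozen}

In this section we prove Theorem~\ref{t:main}. Now $\U=\inte N$, and $u_k\to u$ by
Lemma~\ref{l:unique}. We assume that $\nabla u$ is discontinuous at $x_0=0$, and that
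$u(0)=0$. The first lemma produces a whole arc of frozen slopes at the origin.

\begin{lem}\label{l:arc}
There are a nontrivial arc $\mathcal A\subset\partial N$ and a subsequence of $(u_k)$
such that every $p\in\mathcal A$ is the limit of $\nabla u_k(x_k)$ for some
nondegenerate points $x_k\to0$.
\end{lem}

\begin{proof}
Let $\delta=\frac12\diam\RR(0)>0$. By weak convergence, for each $r>0$ we have
$\diam\nabla u_k(B_r)\geq\delta$ for large $k$. So we can choose a blow-up $\hat u_j$
in Lemma~\ref{l:blowup} with $\diam\nabla\hat u_j(B_1)\geq\delta$. Along a subsequence,
$\nabla\hat u_j(\partial B_1)$ converges to a compact connected subset of $N$. Its
diameter is at least $\delta$ by (P1). It contains no point of $\inte N$ by
Proposition~\ref{p:rigid}. Hence it contains a nontrivial arc of $\partial N$, and (P2)
gives the nondegenerate points.
\end{proof}

Next we select good slopes by a Sard-type argument. Fix a countable dense set of
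directions that contains the normals of all sides. For each of these directions, fix a
countable dense family of parallel lines $L$ such that $u$ is differentiable at
$\mathcal H^1$-a.e.\ point of $L\cap\Omega$. Let $\mathcal L$ be the collection of all
these lines.

\begin{lem}\label{l:sard}
For $\mathcal H^1$-a.e.\ $p\in\partial N$, the outer unit normal $\nu$ at $p$ is
unique, $p$ is not an endpoint of a side, and the following holds. If $L\in\mathcal L$,
$y\in L\cap\Omega$, $y\notin\R\nu$ and $u(y)=p\cdot y$, then $u$ is differentiable at
$y$ and $\nabla u(y)-p$ is not orthogonal to $L$.
\end{lem}

\begin{proof}
The first two properties fail on a countable set. Let $p(t)$ parametrize $\partial N$
by arc length, and let $y(\tau)$ parametrize a compact segment of $L\cap\Omega$. Call
$(\tau,t)$ \emph{bad} if $u(y(\tau))=p(t)\cdot y(\tau)$, the derivative $p'(t)$ exists,
$p'(t)\cdot y(\tau)\neq0$, and the conclusion fails at $y(\tau)$. We must show that the
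values of $t$ occurring in bad pairs form a null set.

The bad pairs are covered by countably many sets $E$ of the following kind. For some
integer $n$, the variable $t$ stays in an interval of length $1/n$, and
$|(p(t')-p(t))\cdot y(\tau)|\geq|t'-t|/n$ whenever $(\tau,t)\in E$ and
$|t'-t|\leq1/n$. For two pairs $(\tau,t)$ and $(\tau',t')$ in $E$ this gives
\begin{align*}
|t'-t|\leq n\,\bigl|u(y(\tau))-u(y(\tau'))-p(t')\cdot(y(\tau)-y(\tau'))\bigr| .
\end{align*}
So $t$ is a Lipschitz function of $\tau$ on the projection of $E$. If $u$ is
differentiable at $y(\tau')$, the right-hand side is $o(|\tau-\tau'|)$, because the
pair $(\tau',t')$ is bad. Hence this Lipschitz function has zero derivative a.e., and
its range is null.
\end{proof}

\begin{lem}\label{l:segment}
Let $p\in\mathcal A$ be as in Lemma~\ref{l:sard}, with normal $\nu$. Then $u=p\cdot x$
on a segment that joins $0$ to $\partial\Omega$ inside $\Omega$, in the direction $\nu$
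or $-\nu$.
\end{lem}

\begin{proof}
Rotate so that $\nu=e_2$. Then $\varphi=u-p\cdot x$ is nonincreasing on vertical
segments of $\Omega$, and $\varphi(0)=0$. If the conclusion fails, there is a rectangle
$Q=[-a,a]\times[-r_-,r_+]\subset\Omega$, with $a,r_\pm>0$, such that $\varphi<0$ on its
top side and $\varphi>0$ on its bottom side.

Let $x_k\to0$ be given by Lemma~\ref{l:arc}, and let $\ell_k\to p\cdot x$ be the
tangent planes of $u_k$ at $x_k$. Let $T_k$ be the component of $\{u_k<\ell_k\}\cap Q$
containing the top side. By vertical monotonicity of $\varphi$, each compact subset of
$\{\varphi<0\}\cap Q$ lies in $T_k$ for large $k$. By (P3) there is a component
$D_k\neq T_k$ with $x_k$ in its closure that meets $\partial Q$. It must meet a lateral
side, say $\{x_1=a\}$ along a subsequence.

Choose $L\in\mathcal L$ crossing $Q$ from bottom to top within $\{0<x_1<a\}$. If $p$
lies on a side of $N$, choose $L$ vertical. There are points $y_k\in D_k\cap L$, and we
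may assume $y_k\to y$. Clearly $\varphi(y)\leq0$, and $\varphi(y)<0$ would force
$y_k\in T_k$. So $\varphi(y)=0$, and $y$ is interior to $Q$. By Lemma~\ref{l:sard}, $u$
has a gradient $q\in N$ at $y$, and $q-p$ is not orthogonal to $L$.

The midpoint of $[p,q]$ lies in $\inte N$. Indeed, otherwise $p$ and $q$ would lie on a
common side. Its normal would be $\nu$, the line $L$ would be vertical, and $q-p$ would
be orthogonal to $L$.

Now blow up at $y$. For scales $r_j\to0$ and sufficiently large $k_j$, the rescalings
of $u_{k_j}$ and $\ell_{k_j}$ converge to $q\cdot x$ and $p\cdot x$, and the rescaled
points $y_{k_j}$ tend to $0$. Lemma~\ref{l:thin} applies with $p_0=p$,
$n=(q-p)/|q-p|$, the profile $|q-p|\,z$, and $b=|q-p|/2$. Let $Q_j$ be the rectangle it
provides, in the original variables. For large $j$ we have $\varphi<0$ on the side of
$Q_j$ corresponding to $z=-1$. So we may take $k_j$ large enough that this side lies in
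$T_{k_j}$.

Since $D_{k_j}$ is connected and leaves $Q_j$, the component of
$\{u_{k_j}<\ell_{k_j}\}\cap Q_j$ containing $y_{k_j}$ meets $\partial Q_j$. By
Lemma~\ref{l:thin} it contains that side. Thus $D_{k_j}=T_{k_j}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $\mathcal A$ contains a nontrivial segment, apply Lemma~\ref{l:segment} to a point
$p$ of that segment. Since $p\cdot\nu=h(\nu)$, we obtain the conclusion.

Suppose that $\mathcal A$ contains no segment, so that its relative interior meets no
side. Apply Lemma~\ref{l:segment} to five different points of this relative interior.
For three of them, $p_1,p_2,p_3$, the segments have the same orientation. Suppose first
that these segments point in the directions $+\nu_j$. Since $p_j$ is the only point of
$N$ with normal $\nu_j$, the function $h$ is differentiable at $\nu_j$, with gradient
$p_j$. For a small fixed $t>0$ and $x\to0$, the constraint gives
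\begin{align*}
u(x)\geq u(t\nu_j)-h(t\nu_j-x)=h(t\nu_j)-h(t\nu_j-x)=p_j\cdot x+o(|x|).
\end{align*}
The points $p_j$ are not collinear. If $m$ is their barycenter, then $u-m\cdot x$ has a
strict local minimum at $0$. This contradicts (P1) and the local uniform convergence
$u_k\to u$. If the segments point in the directions $-\nu_j$, the inequality
$u(x)\leq u(-t\nu_j)+h(x+t\nu_j)$ gives a strict local maximum in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:C1}]
A strictly convex set has no sides, so the second assertion follows directly from
Theorem~\ref{t:main}. For the first, let $x_0$ be a point of discontinuity, and let
$y=x_0+t\nu\in\partial\Omega$ be the endpoint of the segment given by
Theorem~\ref{t:main}. Let $w$ have gradient in $N$ and the boundary values of $u$. If
$t>0$, then $w(x_0)\geq u(y)-th(\nu)=u(x_0)$, so $u(x_0)=u_-(x_0)$. If $t<0$, we find
$u(x_0)=u_+(x_0)$ in the same way.
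\end{proof}

\begin{thebibliography}{99}

\bibitem{ADPZ} K.~Astala, E.~Duse, I.~Prause and X.~Zhong, Dimer models and conformal
structures. arXiv:2004.02599.

\bibitem{BS} R.~Bartnik and L.~Simon, Spacelike hypersurfaces with prescribed boundary
values and mean curvature. \emph{Comm. Math. Phys.} 87 (1982), 131--152.

\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, A variational principle for domino
tilings. \emph{J. Amer. Math. Soc.} 14 (2001), 297--346.

\bibitem{CF} M.~Colombo and A.~Figalli, Regularity results for very degenerate elliptic
equations. \emph{J. Math. Pures Appl.} 101 (2014), 94--117.

\bibitem{DS} D.~De Silva and O.~Savin, Minimizers of convex functionals arising in
random surfaces. \emph{Duke Math. J.} 151 (2010), 487--532.

\bibitem{DKMO} A.~DeSimone, R.~V.~Kohn, S.~M\"uller and F.~Otto, A compactness result
in the gradient theory of phase transitions. \emph{Proc. Roy. Soc. Edinburgh Sect. A}
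131 (2001), 833--844.

\bibitem{HN} P.~Hartman and L.~Nirenberg, On spherical image maps whose Jacobians do
not change sign. \emph{Amer. J. Math.} 81 (1959), 901--920.

\bibitem{JOP} P.-E.~Jabin, F.~Otto and B.~Perthame, Line-energy Ginzburg--Landau
models: zero-energy states. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 1 (2002),
187--202.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, Dimers and amoebae.
\emph{Ann. of Math.} 163 (2006), 1019--1056.

\bibitem{Ko} M.~V.~Korobkov, Properties of the $C^1$-smooth functions with nowhere
dense gradient range. \emph{Siberian Math. J.} 48 (2007), 1019--1028.

\bibitem{La} T.~Lacombe, Average gradient localisation for degenerate elliptic
equations in the plane. arXiv:2601.03078.

\bibitem{LL} T.~Lacombe and X.~Lamy, On $C^1$ regularity for degenerate elliptic
equations in the plane. arXiv:2407.00775.

\bibitem{LaT} P.~Lammers and M.~Tassy, Macroscopic behavior of Lipschitz random
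surfaces. \emph{Probab. Math. Phys.} 5 (2024).

\bibitem{LLP} X.~Lamy, A.~Lorent and G.~Peng, On a generalized Aviles-Giga functional:
compactness, zero-energy states, regularity estimates and energy bounds.
arXiv:2203.05418.

\bibitem{LT} X.~Lamy and R.~Tione, Hyperbolic regularization effects for degenerate
elliptic equations. arXiv:2601.04753.

\bibitem{Le} H.~Lewy, On the non-vanishing of the Jacobian in certain one-to-one
mappings. \emph{Bull. Amer. Math. Soc.} 42 (1936), 689--692.

\bibitem{Mo} C.~Mooney, Minimizers of convex functionals with small degeneracy set.
\emph{Calc. Var. Partial Differential Equations} 59 (2020).

\bibitem{SV} F.~Santambrogio and V.~Vespri, Continuity in two dimensions for a very
degenerate elliptic equation. \emph{Nonlinear Anal.} 73 (2010), 3832--3841.

\bibitem{Sa} O.~Savin, $C^1$ regularity for infinity harmonic functions in two
dimensions. \emph{Arch. Ration. Mech. Anal.} 176 (2005), 351--361.

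\bibitem{Sh} S.~Sheffield, Random surfaces. \emph{Ast\'erisque} 304 (2005).

\end{thebibliography}
\end{document}
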